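\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}

\title{A short proof of strong uniqueness for stochastic evolution
equations with bounded measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Da Prato, Flandoli, Priola and
R\"ockner on pathwise uniqueness for evolution equations with cylindrical
Wiener noise and bounded Borel drift. The proof rests on one
finite-dimensional inequality: a mean square bound for the derivative of a
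smooth stochastic flow, with a constant that depends only on time and on the
supremum norm of the drift. Neither a Zvonkin transformation nor regularity
theory in infinite dimensions is needed. The argument also removes the
restriction on the initial condition in the original theorem.
\end{abstract}

\section{Introduction}

Let $H$ be a real separable Hilbert space. This note concerns the equation
\begin{equation}\label{SPDE}
dX_t=\bigl(AX_t+B(X_t)\bigr)\,dt+dW_t,\qquad X_0=x,
\end{equation}
in which $W$ is a cylindrical Wiener process, $A$ is a negative self-adjoint
operator satisfying Hypothesis~\ref{hyp} below, and $B\colon H\to H$ is an
arbitrary \emph{bounded Borel} map. We show that pathwise uniqueness for
\eqref{SPDE} follows from elementary calculus in $\R^d$.

In finite dimensions the result goes back to Zvonkin~\cite{Zv} and
Veretennikov~\cite{Ver}. Da Prato, Flandoli, Priola and
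R\"ockner~\cite[Theorem 1]{DFPR} proved it in $H$ for $\mu$-a.e.\ $x$, where
$\mu=N(0,-\frac12A^{-1})$, and for random $x$ whose law has a density in
$L^\zeta(\mu)$ for some $\zeta>1$. They remove $B$ from the equation by means
of a Kolmogorov equation on $H$. This calls for second order $L^p(\mu)$
estimates, an It\^o formula for Sobolev functions on $H$, maximal
$L^q$-regularity for $A$, and control of second derivatives along the segment
joining two solutions. Unbounded drifts are treated in~\cite{DFPR2} and
\cite{DFRV}. The latter paper works with $L^2$ estimates, but it still uses a
Zvonkin-type transformation and infinite-dimensional Sobolev spaces, together
with Dirichlet forms. All three papers exclude a null set of initial points.

Uniqueness from every point is known when $B$ has some continuity; see
\cite{DF,ABGS} for H\"older drifts and \cite{Wang,LYL} for Dini drifts. The
stochastic sewing method of~\cite{ABGS} avoids Kolmogorov equations, but its
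authors point out that it does not reach measurable drifts.

Fix a filtered probability space $(\Omega,\F,(\F_t),\P)$ with complete
filtration, a cylindrical $(\F_t)$-Wiener process $W$ and an $\F_0$-measurable
$H$-valued random variable $x$. A \emph{mild solution} of \eqref{SPDE} is an
adapted process $X$ with continuous paths in $H$ for which, almost surely,
\[
X_t=e^{tA}x+\int_0^te^{(t-s)A}B(X_s)\,ds+\int_0^te^{(t-s)A}\,dW_s,
\qquad t\ge0 .
\]

\begin{theorem}\label{main}
Let Hypothesis~\ref{hyp} hold and let $B\colon H\to H$ be bounded and Borel.
For every $\F_0$-measurable $H$-valued $x$, and in particular for every
deterministic $x\in H$, equation \eqref{SPDE} has a mild solution, and any two
mild solutions are indistinguishable. The solution is adapted to the completed
filtration generated by $x$ and $W$.
\end{theorem}

This contains both assertions of \cite[Theorem 1]{DFPR}. Uniqueness from every
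initial point was left open in \cite[Remark 11]{DFPR}, and we know of no
earlier proof of it.

The idea is to compare a solution with the flow $\phi_{s,t}$ of an equation in
$\R^d$ which has the same noise and a smooth drift $b$ in place of $B$. If
$\pi_d$ is the projection onto the first $d$ eigenvectors of $A$, then, path by
path,
\begin{equation}\label{idea}
\pi_dX_t-\phi_{0,t}(\pi_dx)
=\int_0^tD\phi_{s,t}(\pi_dX_s)\bigl[\pi_dB(X_s)-b(\pi_dX_s)\bigr]\,ds .
\end{equation}
By the choice of $d$ and $b$, the bracket can be made small in mean square for
two given solutions at once. Proposition~\ref{key} bounds $D\phi_{s,t}$
independently of $d$ and of the derivatives of $b$. So the two solutions are
arbitrarily close to a common process, and they coincide.

Several ingredients come from earlier work. Identity \eqref{idea} is the
classical Alekseev--Gr\"obner formula; see~\cite{HHJM} for stochastic versions,
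and~\cite{Sh} for a uniqueness proof in $\R^d$ that composes a solution with a
flow. Bounds for $D\phi$ in terms of $\sup|b|$, with constants depending on
$d$, are proved in~\cite{MNP} by methods related to~\cite{Davie}. The closest
precedent for our estimate is the work of Beck, Flandoli, Gubinelli and
Maurelli~\cite{BFGM} on stochastic transport equations in $\R^d$. From it we
take the idea that moments of first derivatives solve a closed parabolic
system, to which an energy estimate applies. What we add is to measure the
energy in the Hilbert--Schmidt norm, along an Ornstein--Uhlenbeck process
started at a \emph{single point}. The standard $L^2$ bound for the Gaussian
divergence then makes the estimate independent of $d$, and the energy at time
zero is a pointwise value. An Ornstein--Uhlenbeck process started at a point
also provides the reference measure in~\cite{LYL}, in a proof of uniqueness in
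law.

Section~\ref{sec2} contains the finite-dimensional estimates,
Section~\ref{sec3} the proof of Theorem~\ref{main}, and Section~\ref{sec4} an
example. The Appendix records a consequence of the finite-dimensional Girsanov
theorem, which is needed only for existence.

\subsection{Assumptions and preliminaries}

Our assumption on $A$ is that of~\cite{DFPR}.

\begin{hypothesis}\label{hyp}
The operator $A$ is self-adjoint and negative definite on $H$, and
$\operatorname{Tr}(-A)^{-1+\delta}<\infty$ for some $\delta\in(0,1)$.
\end{hypothesis}

We use only two standard consequences. First, $H$ has an orthonormal basis
$(e_k)$ with $Ae_k=-\lambda_ke_k$ and $\lambda_k>0$. Second, the
Ornstein--Uhlenbeck process
\[
Z_t=e^{tA}x+\int_0^te^{(t-s)A}\,dW_s
\]
has a version with continuous paths in $H$; see \cite[Chapter 5]{DZ}.

We identify the span of $e_1,\dots,e_d$ with $\R^d$ and write $\pi_d$ for the
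orthogonal projection onto it. The supremum norm is $\|\cdot\|_0$, and
$C_b^\infty$ denotes the smooth functions which are bounded together with each
of their derivatives. For a matrix-valued function $M$ on $\R^d$ we put
\[
\|M\|^2=\sum_{i,j}M_{ij}^2,\qquad \|DM\|^2=\sum_{i,j,k}(\partial_kM_{ij})^2 .
\]
A \emph{regular field} is a map $b\in C_b^\infty(\R^d,\R^d)$, for some $d$,
regarded as a map from $H$ to $H$ through $b(y)=b(\pi_dy)$. For a given regular
field, $d$ can be increased at will.

Throughout, $K=\|B\|_0$, a time $T>0$ is fixed, and
\[
\|\eta\|_T^2=\E\int_0^T|\eta_t|^2\,dt
\]
for a process $\eta$. Let $\B$ be the set of progressively measurable
$H$-valued processes $\beta$ on $[0,T]$ with $|\beta|\le K$. It is complete
under $\|\cdot\|_T$. For $\beta\in\B$ set
\begin{equation}\label{Xbeta}
X^\beta_t=Z_t+\int_0^te^{(t-s)A}\beta_s\,ds .
\end{equation}
The mild solutions on $[0,T]$ are exactly the processes $X^\beta$ with
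$\|\beta-B(X^\beta)\|_T=0$.

The following lemma is the $L^2$ bound for the Gaussian divergence
(cf.\ \cite[Section 1.3]{Nu}). We include its proof.

\begin{lemma}\label{gauss}
Let $\gamma$ be a Gaussian measure on $\R^d$ with mean $m$ and covariance
$\operatorname{diag}(q_1,\dots,q_d)$, where $q_j>0$. For
$M\in C_b^\infty(\R^d,\R^{d\times d})$ and $g\in C_b^\infty(\R^d,\R^d)$,
\[
\Bigl(\int\sum_{i,j}M_{ij}\,\partial_jg_i\,d\gamma\Bigr)^2
\le\int|g|^2\,d\gamma\,
\int\Bigl(\|DM\|^2+\sum_{i,j}q_j^{-1}M_{ij}^2\Bigr)\,d\gamma .
\]
\end{lemma}

\begin{proof}
The adjoint of $\partial_j$ in $L^2(\gamma)$ is
$\partial_j^*=-\partial_j+q_j^{-1}(y_j-m_j)$, and
$\partial_j\partial_k^*=\partial_k^*\partial_j+q_j^{-1}\delta_{jk}$.
Put $f_i=\sum_j\partial_j^*M_{ij}$, so that the integral on the left is
$\int\langle f,g\rangle\,d\gamma$. We have
\[
\int|f|^2\,d\gamma
=\sum_{i,j,k}\int M_{ij}\,\partial_j\partial_k^*M_{ik}\,d\gamma
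=\int\Bigl(\sum_{i,j,k}\partial_kM_{ij}\,\partial_jM_{ik}
+\sum_{i,j}q_j^{-1}M_{ij}^2\Bigr)\,d\gamma .
\]
The last triple sum is at most $\|DM\|^2$, and the Cauchy--Schwarz inequality
gives the claim.
\end{proof}

\section{Finite-dimensional estimates and a comparison formula}\label{sec2}

In Sections~\ref{sec21} and~\ref{sec22} we fix $d$ and
$b\in C_b^\infty(\R^d,\R^d)$ with $\|b\|_0\le K$. We write $A$ also for
$-\operatorname{diag}(\lambda_1,\dots,\lambda_d)$, and we let $w=\pi_dW$, a
$d$-dimensional $(\F_t)$-Brownian motion. Define $\phi_{s,t}(y)$, for $s\le t$
and $y\in\R^d$, by solving, path by path,
\[
\phi_{s,t}(y)=y+\int_s^t\bigl(A\phi_{s,r}(y)+b(\phi_{s,r}(y))\bigr)\,dr
+w_t-w_s .
\]
Equivalently, $\phi_{s,t}(y)=w_t+\psi_{s,t}(y-w_s)$, where $\psi$ is the flow
of the ordinary differential equation
\begin{equation}\label{ode}
\dot z=V(t,z),\qquad V(t,z)=A(z+w_t)+b(z+w_t).
\end{equation}
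We use the usual facts on dependence on initial data
\cite[Chapter V]{Ha}. The map $(s,z)\mapsto\psi_{s,t}(z)$ is $C^1$, it is
smooth in $z$, and
\begin{equation}\label{backward}
\partial_s\psi_{s,t}(z)=-D\psi_{s,t}(z)\,V(s,z).
\end{equation}
The Jacobian matrix $J_{s,t}(y)=D\phi_{s,t}(y)$ satisfies
\begin{equation}\label{jac}
\partial_tJ_{s,t}=\bigl(A+Db(\phi_{s,t})\bigr)J_{s,t},\qquad J_{s,s}=I,
\end{equation}
where $(Db)_{kj}=\partial_jb_k$. Differentiating \eqref{jac} in $y$ and using
Gronwall's lemma, we see that $J_{0,t}(y)$ and each of its $y$-derivatives are
continuous in $(t,y)$ and bounded on $[0,T]\times\R^d$ by deterministic
constants. These constants depend on $d$ and $b$, and they serve only to
justify the computations. Finally, $\phi_{s,t}$ is a measurable function of the
increments of $w$ on $[s,t]$. It is therefore independent of $\F_s$ and has the
law of $\phi_{0,t-s}$.

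\subsection{A dimension-free bound for the Jacobian}\label{sec21}

\begin{proposition}\label{key}
Let $c=\exp(7K^2T+2K\sqrt T)$. For $0\le s\le t\le T$ and $y,v,h\in\R^d$,
\[
\E\bigl[\langle J_{s,t}(y)v,h\rangle^2\bigr]\le c^2|v|^2|h|^2 .
\]
\end{proposition}

\begin{proof}
We may take $s=0$ and $|h|=1$. Consider the symmetric matrix
\[
M(t,y)=\E\bigl[J_{0,t}(y)^*\,hh^*\,J_{0,t}(y)\bigr].
\]
Since $\E[\langle J_{0,t}(y)v,h\rangle^2]=\langle M(t,y)v,v\rangle$, it
suffices to show that $\|M(t,y)\|\le c^2$.

\medskip
\emph{Step 1. The equation for $M$.}
The function $M$ and each of its $y$-derivatives are bounded and continuous on
$[0,T]\times\R^d$. From
$\phi_{0,t+\varepsilon}=\phi_{\varepsilon,t+\varepsilon}\circ
\phi_{0,\varepsilon}$, the chain rule and conditioning on $\F_\varepsilon$, we
get
\[
M(t+\varepsilon,y)=\E\bigl[J_{0,\varepsilon}(y)^*\,
M\bigl(t,\phi_{0,\varepsilon}(y)\bigr)\,J_{0,\varepsilon}(y)\bigr].
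\]
Keep $t$ fixed, apply It\^o's formula in $\varepsilon$ together with
\eqref{jac}, and differentiate at $\varepsilon=0$. With
$L=\frac12\Delta+\langle Ay,D\rangle$ acting on each entry, this gives
\begin{equation}\label{system}
\partial_tM=LM+\sum_kb_k\,\partial_kM+(A+Db)^*M+M(A+Db).
\end{equation}
Here $\partial_t$ is at first a right derivative. As the right-hand side is
continuous, $M$ is $C^1$ in $t$.

\medskip
\emph{Step 2. The energy identity.}
Fix $t\in(0,T]$ and $y\in\R^d$. Let $U$ solve $dU_s=AU_s\,ds+dw_s$ with
$U_0=y$. In the rest of the proof, $M$ and its derivatives are evaluated at
$(t-s,U_s)$, and $b$ at $U_s$. For $s\in[0,t]$ define
\[
N(s)=\E\|M\|^2,\qquad
G(s)=\E\Bigl[\|DM\|^2+4\sum_{i,j}\lambda_jM_{ij}^2\Bigr].
\]
Then $N(0)=\|M(t,y)\|^2$ and $N(t)=\|hh^*\|^2=1$. By It\^o's formula,
\eqref{system} and the symmetry of $M$,
\begin{align*}
N'&=\E\Bigl[\|DM\|^2+2\sum_{i,j}M_{ij}\,(LM-\partial_tM)_{ij}\Bigr]\\
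&=G-2\,\E\sum_{i,j,k}M_{ij}\,b_k\,\partial_kM_{ij}
-4\,\E\sum_{i,j,k}M_{ij}\,M_{ik}\,\partial_jb_k .
\end{align*}
The product rule
$\sum_kM_{ik}\partial_jb_k=\partial_j(Mb)_i-\sum_kb_k\partial_jM_{ik}$ turns
this into
\begin{equation}\label{energy}
N'=G+\E\sum_{i,j,k}M_{ij}\,b_k\bigl(4\,\partial_jM_{ik}-2\,\partial_kM_{ij}\bigr)
-4\,\E\sum_{i,j}M_{ij}\,\partial_j(Mb)_i .
\end{equation}

\medskip
\emph{Step 3. The estimate.}
Since $\sum_{i,j,k}M_{ij}^2b_k^2\le K^2\|M\|^2$, the Cauchy--Schwarz inequality
bounds the absolute value of the first expectation in \eqref{energy} by
$6K\sqrt{NG}$. For $s>0$ the vector $U_s$ is Gaussian, with independent
coordinates of variances $q_j=(1-e^{-2\lambda_js})/(2\lambda_j)$, and
\begin{equation}\label{variance}
\frac1{q_j}=2\lambda_j+\frac{2\lambda_j}{e^{2\lambda_js}-1}
\le2\lambda_j+\frac1s .
\end{equation}
Apply Lemma~\ref{gauss} to the law of $U_s$, with $g=Mb$. Since
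$|Mb|\le K\|M\|$, we obtain
\[
\Bigl|\E\sum_{i,j}M_{ij}\,\partial_j(Mb)_i\Bigr|
\le K\sqrt N\,\sqrt{G+N/s}\le K\sqrt{NG}+\frac{KN}{\sqrt s}.
\]
Because $10K\sqrt{NG}\le G+25K^2N$, it follows that
\[
N'\ge G-10K\sqrt{NG}-\frac{4K}{\sqrt s}\,N
\ge-\Bigl(25K^2+\frac{4K}{\sqrt s}\Bigr)N,\qquad 0<s<t .
\]
Thus the continuous function $e^{25K^2s+8K\sqrt s}N(s)$ is nondecreasing on
$[0,t]$. Comparing its values at $0$ and $t$, we find
$\|M(t,y)\|^2\le e^{25K^2t+8K\sqrt t}\le c^4$.
\end{proof}

\subsection{Comparison with the smooth flow}\label{sec22}

\begin{proposition}\label{compare}
For $\beta\in\B$, $t\le T$ and $k\le d$,
\[
\bigl\|\langle X^\beta_t-\phi_{0,t}(\pi_dx),e_k\rangle\bigr\|_{L^2(\Omega)}
\le c\sqrt T\,\bigl\|\beta-b(X^\beta)\bigr\|_T .
\]
\end{proposition}

\begin{proof}
Put $\xi_s=\pi_dX^\beta_s$ and $v_s=\pi_d(\beta_s-b(X_s^\beta))$. Projecting
\eqref{Xbeta} onto $\R^d$, we get
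\[
\xi_t=\pi_dx+\int_0^t\bigl(A\xi_s+b(\xi_s)+v_s\bigr)\,ds+w_t .
\]
Hence $z_s=\xi_s-w_s$ has Lipschitz paths, and $\dot z_s=V(s,z_s)+v_s$ for
a.e.\ $s$, with $V$ as in \eqref{ode}. By \eqref{backward}, the absolutely
continuous function $s\mapsto\psi_{s,t}(z_s)$ has derivative
$D\psi_{s,t}(z_s)v_s=J_{s,t}(\xi_s)v_s$. Integration over $[0,t]$ gives
\begin{equation}\label{AG}
\xi_t-\phi_{0,t}(\pi_dx)=\int_0^tJ_{s,t}(\xi_s)\,v_s\,ds .
\end{equation}
The pair $(\xi_s,v_s)$ is $\F_s$-measurable, whereas $J_{s,t}(\cdot)$ is
independent of $\F_s$. Proposition~\ref{key} holds for all $y$ and $v$, so
conditioning on $\F_s$ yields
\[
\E\bigl[\langle J_{s,t}(\xi_s)v_s,e_k\rangle^2\bigr]\le c^2\,\E|v_s|^2 .
\]
Now apply the Cauchy--Schwarz inequality to the time integral in \eqref{AG}.
\end{proof}

\subsection{Approximations}

\begin{lemma}\label{approx}
Let $F\colon H\to H$ be bounded and Borel, and let $X,Y$ be continuous
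$H$-valued processes. There are regular fields $b_n$ with
$\|b_n\|_0\le\|F\|_0$ such that
\[
\|(F-b_n)(X)\|_T+\|(F-b_n)(Y)\|_T\to0 .
\]
\end{lemma}

\begin{proof}
We have to approximate $F$ in $L^2(H,\nu;H)$, where $\nu$ is the finite Borel
measure
$\nu(\Gamma)=\int_0^T[\P(X_t\in\Gamma)+\P(Y_t\in\Gamma)]\,dt$.
Bounded continuous maps are dense in this space. Composing such a map with the
nearest-point projection onto the closed ball of radius $\|F\|_0$ does not
increase its distance from $F$. We may therefore assume that $F$ is continuous.
Then $\pi_dF(\pi_dy)\to F(y)$ for every $y$, and each map $\pi_dF|_{\R^d}$ is
the pointwise limit of its mollifications, which are regular fields. Neither
operation increases the supremum norm, so dominated convergence applies.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec3}

It is enough to work on $[0,T]$, since uniqueness allows the solutions for
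different $T$ to be patched together.

\medskip
\emph{Step 1. Uniqueness.}
Let $\beta,\beta'\in\B$, $t\le T$ and $k\ge1$. Given a regular field $b$ with
$\|b\|_0\le K$, take $d\ge k$ and apply Proposition~\ref{compare} to $\beta$
and to $\beta'$. The term $\phi_{0,t}(\pi_dx)$ is the same in both cases, so
the triangle inequality gives
\begin{equation}\label{stab}
\bigl\|\langle X^\beta_t-X^{\beta'}_t,e_k\rangle\bigr\|_{L^2(\Omega)}
\le c\sqrt T\Bigl(\|\beta-B(X^\beta)\|_T+\|\beta'-B(X^{\beta'})\|_T\Bigr)
\end{equation}
with $b$ in place of $B$. The constant $c$ depends neither on $b$ nor on $d$.
Lemma~\ref{approx}, applied to $B$, $X^\beta$ and $X^{\beta'}$, therefore shows
that \eqref{stab} holds as written.

If $X^\beta$ and $X^{\beta'}$ are mild solutions, with $\beta=B(X^\beta)$ and
$\beta'=B(X^{\beta'})$, the right-hand side of \eqref{stab} vanishes. Hence
$X^\beta_t=X^{\beta'}_t$ almost surely for every $t$. By continuity, the two
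solutions are indistinguishable.

\medskip
\emph{Step 2. Existence.}
By Lemma~\ref{approx}, choose regular fields $b_n$ with $\|b_n\|_0\le K$ and
$\|(B-b_n)(Z)\|_T\to0$. Lemma~\ref{girsanov} in the Appendix gives
\begin{equation}\label{unif}
\varepsilon_n:=\sup_{\beta\in\B}\|(B-b_n)(X^\beta)\|_T\to0 .
\end{equation}
Since $b_n$ is Lipschitz, Picard iteration provides a mild solution $X^n$ of
\eqref{SPDE} with $b_n$ in place of $B$, adapted to the completed filtration
generated by $x$ and $W$. We have $X^n=X^{\beta^n}$ with
$\beta^n=b_n(X^n)\in\B$, and $\|\beta^n-B(X^n)\|_T\le\varepsilon_n$. By
\eqref{stab}, for each $d$,
\[
\|\pi_d(X^n-X^m)\|_T\to0\qquad\text{as }n,m\to\infty .
\]
Moreover, \eqref{unif} gives, for every $l$,
\[
\|\beta^n-\beta^m\|_T\le\varepsilon_n+\varepsilon_m+2\varepsilon_l
+\|b_l(X^n)-b_l(X^m)\|_T .
\]
The last term tends to zero as $n,m\to\infty$, because $b_l$ is a Lipschitz
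function of finitely many coordinates. Thus $(\beta^n)$ is a Cauchy sequence.
Let $\beta\in\B$ be its limit and put $X=X^\beta$. By \eqref{Xbeta},
\[
\E\sup_{t\le T}|X^n_t-X_t|^2\le T\,\|\beta^n-\beta\|_T^2\to0,
\]
so $X$ is adapted to the same filtration as the $X^n$. Finally,
\[
\|\beta-B(X)\|_T\le\|\beta-\beta^n\|_T+\varepsilon_n+2\varepsilon_l
+\|b_l(X^n)-b_l(X)\|_T .
\]
Letting $n\to\infty$ and then $l\to\infty$, we get $\|\beta-B(X)\|_T=0$. Hence
$X$ is a mild solution. \qed

\begin{remark}
The proof also works for $H=\R^d$ and $A=0$. In that case $q_j=s$, and the
bound in \eqref{variance} still holds. This gives Veretennikov's theorem for
$dX_t=B(X_t)\,dt+dW_t$, from every initial point.
\end{remark}

\section{An example}\label{sec4}

As observed in \cite[Section 4.3]{DFPR}, a deterministic equation may lose
uniqueness at initial points which form a $\mu$-null set, and an almost
everywhere theorem says nothing about such points. Here is a simple case
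covered by Theorem~\ref{main}.

Let $A$ be the Dirichlet Laplacian on $H=L^2(0,\pi)$. Then $\lambda_k=k^2$, and
Hypothesis~\ref{hyp} holds for $\delta<1/2$. Set $B(y)=y/|y|$ for $y\ne0$ and
$B(0)=0$. The equation $\dot X=AX+B(X)$ with $X_0=0$ has the mild solutions
\[
X_t=0\qquad\text{and}\qquad X_t=\pm k^{-2}\bigl(1-e^{-k^2t}\bigr)e_k,
\quad k\ge1 .
\]
After space--time white noise is added, there is exactly one solution starting
from $0$.

\section*{Appendix: A consequence of Girsanov's theorem}

\begin{lemma}\label{girsanov}
For every bounded Borel map $F\colon H\to H$ and every $\beta\in\B$,
\[
\|F(X^\beta)\|_T^4\le Te^{K^2T}\,\|F\|_0^2\,\|F(Z)\|_T^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{approx}, applied to $F$, $X^\beta$ and $Z$, we may assume that
$F=F\circ\pi_d$ for some $d$. Let $w=\pi_dW$ and
\[
\rho=\exp\Bigl(-\int_0^T\langle\pi_d\beta_s,dw_s\rangle
-\frac12\int_0^T|\pi_d\beta_s|^2\,ds\Bigr).
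\]
Since $|\beta|\le K$, we have $\E[\rho\,|\,\F_0]=1$ and
$\E[\rho^{-1}]\le e^{K^2T}$. By Girsanov's theorem in $\R^d$
\cite[Section 3.5]{KS}, the process $w_t+\int_0^t\pi_d\beta_s\,ds$ is an
$(\F_t)$-Brownian motion on $[0,T]$ under $\rho\,\P$, and the law of $x$ is
unchanged. So $\pi_dX^\beta$ has under $\rho\,\P$ the law that $\pi_dZ$ has
under $\P$. The Cauchy--Schwarz inequality gives
\[
\|F(X^\beta)\|_T^4
\le T\,\E[\rho^{-1}]\;\E\Bigl[\rho\int_0^T|F(X^\beta_t)|^4\,dt\Bigr]
\le Te^{K^2T}\,\E\int_0^T|F(Z_t)|^4\,dt ,
\]
and the claim follows.
\end{proof}

\end{document}
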